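# Posterior Sampling for Sparsity Estimation in Polynomial Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** Optimal estimation of a sparsity pattern rests on the posterior distribution, which is a mixture over exponentially many patterns. Message passing approximates its marginals but does not give access to the distribution itself. This paper considers Gaussian measurements of jointly sparse Gaussian vectors with a fixed sparsity rate $\kappa$. It is shown that the posterior can be sampled in polynomial time with vanishing total variation error, and that the marginal likelihood can be computed with vanishing relative error. The one requirement is a scalar condition which says that no phase transition occurs as coordinates are revealed. At high SNR, this condition holds at every sampling rate above the message passing threshold, even for a single vector. If the diversity exceeds a constant times $\log^3(1/\kappa)$, it holds at every sampling rate and every SNR. Under the same condition, the replica formula gives the total mutual information to within a bounded number of nats.

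## I. Introduction

A basic question in sparsity pattern estimation is how much is lost by insisting on an efficient algorithm. Reeves and Gastpar [1] studied this question for $J$ vectors with a common pattern, and found that the *diversity* $J$ can narrow the gap between efficient and unconstrained estimators.

The average behavior of a coordinate is now well understood. For one vector of length $n$, the replica formula gives the mutual information up to $o(n)$ [2], [3]. Approximate message passing (AMP) [4], [5] attains the optimal mean squared error outside a so-called hard phase. Predictions for several vectors, including the shrinking of this phase with $J$, appear in [6], [7]. These results do not allow one to draw a pattern from the posterior, to find the posterior probability of a general event, or to evaluate the marginal likelihood.

Known samplers with total variation guarantees need much stronger assumptions than AMP does. They require a posterior that concentrates on one pattern [8], a number of measurements superlinear in the sparsity [9], or a log-concave decomposition, which is available when the number of measurements per unknown is large enough [10]. Diffusion samplers built on AMP work at lower sampling rates, but their guarantees are in normalized Wasserstein distance or normalized smoothed divergence [11], [12]. Such guarantees allow the output to be singular with respect to the posterior.

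### A. Overview of Contributions

The main results are as follows.

- We construct an efficiently computable distribution whose expected divergence from the posterior is bounded independently of $n$. This gives polynomial-time posterior sampling in total variation, and it improves the error in the replica formula from $o(n)$ to $O(1)$.
- At high SNR, these results hold down to the AMP threshold. To our knowledge, no total variation sampler was known to reach this threshold, even for $J=1$. A sampler for the hard phase below it would outperform AMP.
- Diversity of order $\log^3(1/\kappa)$ makes posterior sampling tractable at all sampling rates and all SNRs.

Theorems 1 and 2 give the divergence bound and the sampler. Theorem 3 gives the finite-length estimate on which they rest. Theorems 4 and 5 describe the effect of diversity and SNR.

Several ingredients come from earlier work. The proposal is a form of guided decimation [13], whose range of validity in related models was predicted in [14]. The comparison of information bounds follows the area argument [15], [2] and the interpolation method [16], [3]. The local convexity proof uses the strategy of [17], [18], and the integration by parts is in the spirit of [19]. The resampling bound follows [20]. For spin glasses, total variation samplers were obtained in [21], [22], and [22] also corrects a proposal of bounded divergence. The new step here is to carry out the area argument with a total error of $O(1)$. This removes the need to estimate any correlation of the posterior.

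### B. Problem Formulation

Fix $\kappa\in(0,1/2)$, $J\ge1$ and $\sigma>0$. Let $X\in\mathbb R^{n\times J}$ have columns $X_j$ and independent rows $X(i)$ with law
$$p=(1-\kappa)\delta_0+\kappa\,\mathcal N(0,I_J).$$
The sparsity pattern is $S=\{i:X(i)\ne0\}$. We observe
$$Y_j=A_jX_j+W_j,\qquad j=1,\dots,J, \tag{1}$$
where the known matrices $A_j\in\mathbb R^{m\times n}$ have i.i.d. $\mathcal N(0,1/n)$ entries and $W_j\sim\mathcal N(0,\sigma^2I_m)$. The signal, matrices and noise vectors are independent. With $\mathsf{SNR}=\kappa/\sigma^2$, this is the model of [1], except that $|S|$ is binomial rather than fixed.

We write $r=m/n$ and assume that $r\to r_0>0$. The posterior law of $X$ is denoted by $\mu$. The *marginal likelihood* $\mathcal Z$ is the density of $Y$ given $A$.

Running times count real arithmetic operations, scalar random draws, and evaluations of the fixed functions defined in Section II or their inverses. Each such evaluation reduces to one-dimensional integration or root finding.

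### C. Notations

The Euclidean or Frobenius norm is $|\cdot|$ and the operator norm is $\|\cdot\|$. The $i$th column of $A_j$ is $A_j(i)$, and $A$ is the block diagonal matrix with blocks $A_j$. Constants $c,C>0$ and the constants in $O(\cdot)$ depend only on $(\kappa,J,\sigma,r_0)$. Logarithms are natural.

## II. Joint Posterior Bounds

Our bounds are stated in terms of the channel $U=sX+\sqrt s\,Z$, where $X\sim p$ and $Z\sim\mathcal N(0,I_J)$. Given $U=u$, the input has law
$$p_{s,u}(dx)=\exp\big(u\cdot x-\tfrac s2|x|^2-\Lambda_s(u)\big)\,p(dx),$$
where $\Lambda_s$ is the normalization. Its mean is $\eta_s=\nabla\Lambda_s$ and its covariance is $D_s=\nabla^2\Lambda_s$. Define
$$\iota(s)=I(X;U),\qquad M(s)=\tfrac1J\,\mathbb E\operatorname{tr}D_s(U),\qquad V(s)=\tfrac1J\,\mathbb E\operatorname{tr}D_s(U)^2 .$$
Then $\iota'=JM/2$ and $M'=-V$ [23].

When only a fraction $a$ of the rows of $X$ is unknown, the state evolution equation and its stability parameter are
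$$s\big(\sigma^2+aM(s)\big)=r,\qquad \theta=\frac{a\,s^2V(s)}{r}. \tag{2}$$
We call the rate $r$ **regular** if $\theta<1$ for every $a\in[0,1]$ and every solution $s$.

All solutions lie in $[r/(\sigma^2+\kappa),\,r/\sigma^2]$. At a solution, the function $\sigma^2+aM(s)-r/s$ has derivative $r(1-\theta)/s^2$. Hence a regular rate has a unique solution $s(a,r)$, this solution is smooth in $(a,r)$, and the regular rates form an open set. We fix a compact interval $\mathcal R$ of regular rates with $r_0$ in its interior whenever $r_0$ is regular.

The solutions of (2) are the critical points of the replica potential
$$\Phi_{a,r}(s)=a\,\iota(s)+\frac J2\Big(r\log\frac r{s\sigma^2}-r+s\sigma^2\Big).$$
We put $\Phi(r)=\Phi_{1,r}(s(1,r))$.

### A. Sequential Proposal

Given $(Y,A)$, generate $x\in\mathbb R^{n\times J}$ by performing the following steps for $i=1,\dots,n$.

1. Subtract the rows already drawn: $Y'_j=Y_j-\sum_{l<i}A_j(l)x_j(l)$.
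2. Apply the estimator of Section III to $Y'$, using only columns $i+1,\dots,n$. It returns residuals $\psi_1,\dots,\psi_J\in\mathbb R^m$.
3. Set $u_j=\langle A_j(i),\psi_j\rangle$ and $s=s(1-i/n,r)$, and draw $x(i)\sim p_{s,u}$.

Let $q$ be the law of the output. Its density with respect to $p^{\otimes n}$ is the product of the densities in step 3. A sample and its density are computed in time $O(n^3\log n)$.

**Theorem 1.** *If $r_0$ is regular, then for all large $n$,*
$$\mathbb E\,\mathrm{KL}(\mu\,\|\,q)\le C\qquad\text{and}\qquad \big|I(X;Y|A)-n\Phi(m/n)\big|\le C .$$

Neither bound is normalized by $n$. Thus the $n$ approximate conditional laws together lose only a bounded number of nats.

### B. Posterior Sampling

Draw $x^1,\dots,x^L$ independently from $q$ and give each the weight
$$w(x)=\frac{(2\pi\sigma^2)^{-mJ/2}\exp\big(-|Y-Ax|^2/2\sigma^2\big)}{(dq/dp^{\otimes n})(x)} .$$
Output one of them with probability proportional to its weight. Let $\hat\mu$ be the law of the output given $(Y,A)$, and let $\hat{\mathcal Z}$ be the average weight.

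**Theorem 2.** *If $r_0$ is regular, then for all large $n$ and all $L\ge2$, this procedure runs in time $O(Ln^3\log n)$ and satisfies*
$$\mathbb E\,\|\hat\mu-\mu\|_{\rm TV}\le\frac C{\log L},\qquad \mathbb E\,\big|\hat{\mathcal Z}/\mathcal Z-1\big|\le\frac C{\log L}.$$

Any choice $L\to\infty$, such as $L=n$, makes both errors vanish. No test, even one that sees the data and has unlimited computation, can then distinguish the output from the true signal with nonvanishing advantage. Also, by Hoeffding's inequality, $\lceil\log^2n\rceil$ independent runs estimate all $n$ posterior inclusion probabilities with maximum error $o(1)$. The decay in $L$ is slow, and we do not claim a polynomially small error.

If $|S|$ is revealed, as in [1], one repeats the sampler until its pattern has that size, stopping after $n^3$ runs. On average over $|S|$, conditioning at most doubles the total variation error. The probability that the true size has $\hat\mu$-mass below $n^{-2}$ is at most $\mathbb E\|\hat\mu-\mu\|_{\rm TV}+(n+1)n^{-2}$. So the error still vanishes, on average over the binomial size.

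## III. Two-Stage Estimation Bounds

This section describes the estimator used in step 2. It acts on a system (1) with $N\le n$ columns, whose matrix entries still have variance $1/n$. Put $a=N/n$ and $s=s(a,r)$.

### A. Message Passing

The first stage is a fixed number $t$ of AMP iterations. Let
$$\chi_0=a\kappa,\qquad s_l=r/(\sigma^2+\chi_l),\qquad \chi_{l+1}=aM(s_l).$$
Starting from $x^0=0$ and $\psi^{-1}=0$, set
$$(\sigma^2+\chi_l)\psi^l=Y-Ax^l+\chi_l\psi^{l-1},\qquad u^l=A^T\psi^l+s_lx^l,\qquad x^{l+1}=\eta_{s_l}(u^l), \tag{3}$$
where $\eta$ acts on each row. The following description is due to Bayati and Montanari [5]; see [24] for several matrices.

**Proposition 1 (State Evolution).** *Fix $t$, and let $m/n\to r$ and $N/n\to a>0$. Suppose that $X$ has $K$ nonzero rows, which are i.i.d. $\mathcal N(0,I_J)$, and that $K/N\to\kappa$. Put $g^l=u^l-s_lX$ and $z^l=(\sigma^2+\chi_l)\psi^l-W$.*

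*(a) Averages of pseudo-Lipschitz functions of any order over the rows of $(X,g^0,\dots,g^t)$ converge in probability. In the limiting law, $X\sim p$, and the $g^l$ are centered jointly Gaussian, independent of $X$, with covariances $s_{\min(k,l)}I_J$. The same holds for the entries of $(W_j,z_j^0,\dots,z_j^t)$. There the $z^l_j$ are centered jointly Gaussian, independent of $W_j$, with covariances $\chi_{\max(k,l)}$.*

*(b) Let $P_j$ and $Q_j$ project onto the spans of $(\psi_j^l)_{l\le t}$ and $(X_j-x_j^l)_{l\le t}$. Condition on $X$, $W$ and the iterates through $u^t$. Then $P_jA_j$ and $A_jQ_j$ are determined, and the matrices $P_j^\perp A_jQ_j^\perp$ are distributed as $P_j^\perp\tilde A_jQ_j^\perp$, where $\tilde A$ is an independent copy of $A$.*

In particular,
$$\tfrac1n\langle\psi_j^k,\psi_j^l\rangle\to s_{\min(k,l)},\qquad \tfrac1n\langle X_j-x_j^k,X_j-x_j^l\rangle\to\chi_{\max(k,l)}. \tag{4}$$

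### B. Local Refinement

Let $\Lambda_s^*$ be the convex conjugate of $\Lambda_s$, and define
$$F(x)=\frac{|Y-Ax|^2}{2\sigma^2}+\sum_{i=1}^N\varphi(x(i)),\qquad \varphi=\Lambda_s^*-\tfrac s2|\cdot|^2 .$$
This function need not be convex. The second stage runs $O(\log n)$ steps of gradient descent on $F$ from $x^t$, with a small constant step size. At the final point $x$ it returns $\psi=(Y-Ax)/\sigma^2$. If some $|\psi_j|^2$ exceeds $2sn$, it returns zero instead.

The relevant properties of the residual are
$$\alpha_j=\frac{\langle W_j,\psi_j\rangle}{n\sigma^2},\qquad \beta_j=\frac{|\psi_j|^2}n . \tag{5}$$
In step 2 of the proposal, column $i$ acts as a small amount of extra noise. The next result allows for this.

**Theorem 3.** *Let $r_0$ be regular. The constants in the estimator can be chosen so that the following holds for all large $n$, all $m/n\in\mathcal R$ and all $0\le N\le n$. If the rows of $X$ are i.i.d. with law $p$, and $W_j$ has variance $\sigma_j^2=\sigma^2+d_j/n$ with $d_j\ge0$, then*
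$$|\mathbb E\alpha_j-s|+|\mathbb E\beta_j-s|+\mathbb E(\alpha_j-s)^2+\mathbb E(\beta_j-s)^2\le\frac{C(1+|d|^2)}n .$$

State evolution alone gives no rate here, and concentration suggests only $n^{-1/2}$. The rate $1/n$ for the bias is what allows the errors of $n$ steps to be summed.

## IV. Computation–Diversity Tradeoff

We now identify regular rates. By (2), every $r>\sup_s s^2V(s)$ is regular at every SNR. The next result shows that a finite diversity removes all restrictions.

**Theorem 4 (High Diversity).** *There is an absolute constant $C_*$ such that, if $J\ge C_*\log^3(1/\kappa)$, then every $r>0$ is regular for every $\sigma>0$.*

For such $J$, Theorem 2 applies even when each vector has fewer measurements than nonzero entries. For smaller $J$, the relevant quantity is the noiseless AMP threshold
$$r_{\rm AMP}=\sup_{s>0}\,sM(s).$$

**Theorem 5 (High SNR).** *Fix $\kappa$, $J$ and $r>r_{\rm AMP}$. Then $r$ is regular for all sufficiently large $\mathsf{SNR}$.*

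To see why this threshold is the natural limit, let $\kappa<r<r_{\rm AMP}$ and choose $\bar s$ with $\bar sM(\bar s)>r$. With $a=1$, induction gives $s_l\le\bar s$ at every SNR, so the error of AMP stays above $M(\bar s)$. In contrast, the asymptotic minimum error tends to zero with $\sigma$ [25], and a posterior sample has twice the minimum error. A sampler in this range would therefore outperform AMP. This is conjectured to be impossible in polynomial time, and is known to be impossible for a broad class of first-order methods [26].

Regularity has a similar meaning at any SNR. Suppose that $\theta>1$ at a solution $\bar s$ of (2). Then $\mathcal A(s)=(r/s-\sigma^2)/M(s)$ is increasing at $\bar s$, so its minimum $a'$ on $(0,\bar s]$ is first attained at some $s'<\bar s$. The point $s'$ is the AMP fixed point for the fraction $a'$. Since $\Phi_{a',r}'=\frac J2M\,(a'-\mathcal A)$, we have $\Phi_{a',r}(\bar s)<\Phi_{a',r}(s')$, which is the defining property of the hard phase. Apart from the marginal case $\theta=1$, regularity thus fails only if revealing some rows produces a problem in the hard phase.

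## V. Proofs

All estimates in Sections V-A to V-D are uniform over $r\in\mathcal R$ and $a\in[0,1]$. On this compact set, $\theta$ is bounded away from one.

Let $\varpi(u)=p_{s,u}(x\neq0)$. Direct calculation gives
$$\Lambda_s(u)=\log\Big(1-\kappa+\kappa(1+s)^{-J/2}e^{|u|^2/(2+2s)}\Big),\qquad (1+s)D_s=\varpi I+\varpi(1-\varpi)\frac{uu^T}{1+s}. \tag{6}$$
Hence $cI\preceq D_s\preceq CI$.

Call a map of $\mathbb R^J$ *nearly linear* if it is a multiple of the identity plus a Schwartz function. By (6), $\eta_s$ is nearly linear. If a nearly linear gradient map has Jacobian between $cI$ and $CI$, its inverse is also nearly linear. So $\nabla\varphi=\eta_s^{-1}-s\,\mathrm{id}$ is nearly linear, and
$$\nabla^2F(x)=A^TA/\sigma^2+D(x)^{-1}-sI, \tag{7}$$
where $D(x)$ has one block $D_s(\eta_s^{-1}(x(i)))$ for each row $i$.

### A. Proof of Theorem 1

We use Theorem 3, which is proved in Section V-D. Write $I_m=I(X;Y|A)$. Evaluating the densities at the true signal gives
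$$\mathbb E\,\mathrm{KL}(\mu\|q)=I_m-\mathbb E\log\frac{dq}{dp^{\otimes n}}(X). \tag{8}$$

*Step 1: the gain from one row.* Consider step $i$ with the earlier rows equal to their true values, and condition on $X(i)=x$. The estimator sees a system with $N=n-i$ columns and noise $W_j'=W_j+x_jA_j(i)$. This is the setting of Theorem 3 with $d_j=x_j^2$.

Given $W'$ and the remaining columns and rows, the vectors $A_j(i)$ are independent Gaussians with mean $x_jW'_j/(n\sigma_j^2)$ and covariance $\sigma^2I/(n\sigma_j^2)$. Therefore
$$u_j=\alpha_j'x_j+\sqrt{\beta_j'}\,Z_j,\qquad(\alpha_j',\beta_j')=\frac{\sigma^2}{\sigma_j^2}(\alpha_j,\beta_j),$$
in distribution, with $Z$ standard Gaussian and independent of $(\alpha',\beta')$. The primed variables satisfy the bound of Theorem 3 with right side $C(1+|x|^4)/n$.

Consider $\mathbb E_Z[u\cdot x-\frac s2|x|^2-\Lambda_s(u)]$ as a function of $(\alpha',\beta')$. A derivative in $\beta_j'$ acts on $\Lambda_s$ as $\frac12\partial_j^2$. So all second derivatives of this function are bounded by $C(1+|x|^2)$, and so are its first derivatives at $\alpha'_j=\beta'_j=s$. Expanding about that point and averaging over $x$ gives
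$$\mathbb E\log\frac{dp_{s,u}}{dp}(X(i))=\iota\big(s(N/n,r)\big)+O(1/n).$$

*Step 2: the total gain.* Since $s(a,r)$ is a critical point, $\frac d{da}\Phi_{a,r}(s(a,r))=\iota(s(a,r))$. Also, $\Phi_{0,r}(s(0,r))=0$. Summing over $i$ yields
$$\mathbb E\log\frac{dq}{dp^{\otimes n}}(X)=n\Phi(r)+O(1). \tag{9}$$
By (8), $I_{m'}\ge n\Phi(m'/n)-C$ whenever $m'/n\in\mathcal R$. It remains to prove $I_m\le n\Phi(r)+C$.

*Step 3: a Poisson number of measurements.* Let $s=s(1,r)$. For $\tau\in[0,1]$, observe $X$ in white Gaussian noise at signal-to-noise ratio $(1-\tau)s$. Observe also a $\mathrm{Poisson}(\tau m)$ number of rounds, where a round is one measurement of each vector. Let $H(\tau)$ be the mutual information, given the matrices and the number of rounds.

For a given number of rounds, let $\tilde M$ be the minimum mean squared error per entry. By the maximum entropy property of the Gaussian law, one more round adds at most $\frac J2\log(1+\tilde M/\sigma^2)$ nats. The I-MMSE identity [23] therefore gives
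$$H'(\tau)\le\frac{nJ}2\,\mathbb E\big[r\log(1+\tilde M/\sigma^2)-s\tilde M\big]\le\frac{nJ}2\Big(r\log\frac r{s\sigma^2}-r+s\sigma^2\Big).$$
The last step maximizes over $\tilde M$. Since $H(0)=n\iota(s)$, we obtain $\mathbb E I_{\mathsf m}\le n\Phi(r)$ for $\mathsf m\sim\mathrm{Poisson}(m)$.

*Step 4: a fixed number of measurements.* Put
$$\Delta(m')=I_{m'}-n\Phi(r)-(m'-m)\Phi'(r).$$
This function is concave, because the rounds are i.i.d. given $X$. For every $m'\ge0$,
$$\Delta(m')\ge-C\big(1+(m'-m)^2/n\big).$$
This follows from Step 2 if $m'/n\in\mathcal R$, and from $I_{m'}\ge0$ otherwise. Step 3 says that $\mathbb E\Delta(\mathsf m)\le0$, so $\mathbb E\Delta(\mathsf m)_+\le C$.

If $|m'-m|\le\sqrt m$, concavity gives
$$\Delta(m')\ge\tfrac12\Delta(m)+\tfrac12\Delta(2m'-m)\ge\tfrac12\Delta(m)-C.$$
The probability that $\mathsf m$ lies in this range is bounded below. Hence $\Delta(m)\le C$. Together with (8) and (9), this proves the theorem. ∎

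### B. Proof of Theorem 2

Condition on $(Y,A)$. Put $\Theta=d\mu/dq=w/\mathcal Z$ and $\delta=\mu(\Theta>\sqrt L)$. The negative part of $\log\Theta$ has $\mu$-mean at most one, so
$$\delta\le 2\big(\mathrm{KL}(\mu\|q)+1\big)/\log L .$$
For $|f|\le1$, split $\Theta f$ according to whether $\Theta\le\sqrt L$. The truncated part has second moment at most $\sqrt L$ under $q$. Hence
$$\mathbb E\Big|\frac1L\sum_l\Theta(x^l)f(x^l)-\int f\,d\mu\Big|\le L^{-1/4}+2\delta .$$
The case $f=1$ bounds $\mathbb E|\hat{\mathcal Z}/\mathcal Z-1|$. Normalizing the weights changes the displayed average by at most $|\hat{\mathcal Z}/\mathcal Z-1|$. Thus $\|\hat\mu-\mu\|_{\rm TV}\le2L^{-1/4}+4\delta$. Now average over $(Y,A)$ and apply Theorem 1. ∎

### C. Local Convexity

Consider the system of Section III with $d=0$, and condition on its sparsity pattern, of size $K$. Call $(m,N,K)$ *admissible* if $m/n\in\mathcal R$, $N\le n$ and $|K-\kappa N|\le n^{2/3}$.

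**Lemma 1.** *There are constants $c_1,C_1$ with the following property. For every small enough $\varepsilon>0$ there is a $t$ such that, with probability tending to one uniformly over admissible triples:*

*(a) $\|A\|\le C_1$ and $|X|,|W|,|x^t|\le C_1\sqrt n$;*

*(b) $|\nabla F(x^t)|\le c_1\varepsilon\sqrt n/2$, and the quantities (5) for the residual $(Y-Ax^t)/\sigma^2$ are within $\varepsilon$ of $s$;*

*(c) $\nabla^2F(x)\succeq2c_1I$ whenever $|x-x^t|\le5\varepsilon\sqrt n$.*

The proof uses Gordon's comparison inequality in the following form [27].

**Proposition 2 (Gordon).** *Let $G$, $g$ and $\xi$ have i.i.d. standard Gaussian entries. Take the minimum below over a compact parameter set on which the vector $v$ depends continuously, and the maximum over a compact set of vectors $w$. For any continuous function $H$ of the parameter and $w$, and any real $b$,*
$$\mathbb P\Big(\min\max\big[\langle w,Gv\rangle+H\big]<b\Big)\le2\,\mathbb P\Big(\min\max\big[|v|\langle g,w\rangle+|w|\langle\xi,v\rangle+H\big]\le b\Big).$$

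*Proof of Lemma 1.* We choose the constants uniformly in $(r,a)$. It then suffices to treat sequences along which $r$ and $a$ converge.

Suppose first that $a\to0$. Then $s\to r/\sigma^2$ and $\|A^TA-rI\|\to0$, so (c) follows from (7). Also, $X$ and $A^TW$ have norm $o(\sqrt n)$. Induction in (3) gives $x^l=o(\sqrt n)$ and $\psi^l=W/\sigma^2+o(\sqrt n)$, which proves (a) and (b).

Now let the limit $a$ be positive. Then $s_l$ increases strictly and $\chi_l$ decreases strictly, so the limiting Gram matrices (4) are invertible. By Dini's theorem, $s_l\to s$ uniformly in $(r,a)$. Write $o_t(1)$ for errors that vanish when $n\to\infty$ and then $t\to\infty$, uniformly in the limits $(r,a)$.

*Step 1: approximate stationarity.* Part (a) follows from Proposition 1 and the usual bound on the norm of a Gaussian matrix. By (4), both $\psi^t-\psi^{t-1}$ and $x^{t+1}-x^t$ have norm $o_t(1)\sqrt n$. By (3), up to errors of this size,
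$$(Y-Ax^t)/\sigma^2=\psi^t,\qquad\eta_s^{-1}(x^t)=u^t=A^T\psi^t+sx^t .$$
Hence $|\nabla F(x^t)|=o_t(1)\sqrt n$. Both quantities (5), evaluated at $\psi^t$, tend to $s_t$. This proves (b) for large $t$, once $c_1$ and $\varepsilon$ are fixed.

*Step 2: the part of the matrix seen by AMP.* Fix $j$ and omit it from the notation. Define $\Gamma$ by $\Gamma\psi^l=g^l$ for $l\le t$ and $\Gamma P^\perp=0$. Put $B=A-\Gamma^T$. By (3),
$$B^T\psi^l=s_l(X-x^l),\qquad\text{so}\qquad PB=PBQ. \tag{10}$$
Proposition 1 and Gaussian integration by parts show that $\langle g^k,X-x^l\rangle/n$ and $-\chi_l\langle\psi^k,\psi^{l-1}\rangle/n$ have the same limit. Hence $\Gamma^T(X-x^l)=-\chi_l\psi^{l-1}+o(\sqrt n)$, and (3) gives $B(X-x^l)=z^l+o(\sqrt n)$. Comparing Gram matrices, we get
$$|BQv|^2=r|Qv|^2+o(1)\quad\text{uniformly for }|v|\le1. \tag{11}$$

Let $\Pi$ project onto the part of the range of $P$ that is orthogonal to $\psi^t$. Choose an orthonormal basis of this space by the Gram–Schmidt procedure, and let $\gamma^1,\dots,\gamma^t$ be its images under $\sqrt n\,\Gamma$. Then
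$$|\Pi\Gamma^Tv|^2=\frac1n\sum_{k=1}^t\langle\gamma^k,v\rangle^2 .$$
By Proposition 1 and (4), in the limiting empirical law the $\gamma^k_j$ are i.i.d. standard Gaussian and independent of $(X,u^t)$.

*Step 3: comparison.* We must bound $\langle v,\nabla^2F(x)v\rangle$ from below, over $|v|=1$ and $x$ in the ball. Condition as in Proposition 1(b). For each $j$,
$$|Av|^2\ge|\Pi Bv+\Pi\Gamma^Tv|^2+|P^\perp BQv+P^\perp\tilde AQ^\perp v|^2 .$$
Bound the last square using $|y|^2\ge\max_w(2\langle w,y\rangle-|w|^2)$, with $w$ in a large fixed ball in the range of $P^\perp$. Apply Proposition 2 to each $\tilde A_j$ in turn. At the cost of a factor $2^J$ in probability, that square is replaced by a quantity which is at least
$$\Big(\big(|P^\perp BQv|^2+r|Q^\perp v|^2\big)^{1/2}-|\langle\gamma^0,v\rangle|/\sqrt n\Big)_+^2-o(1).$$
Here $\gamma^0$ is a new standard Gaussian vector. The error is uniform in $v$ because $Q$ has bounded rank.

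Restore the index $j$ and define
$$e_j=\sqrt{\tfrac sn}\,\langle X_j-x_j^t,v_j\rangle,\qquad\rho_j=\big(r|v_j|^2-e_j^2\big)_+^{1/2},\qquad b_j=\Big(\frac1n\sum_{k=0}^t\langle\gamma_j^k,v_j\rangle^2\Big)^{1/2}.$$
By (10), the component of $B_jv_j$ along $\psi_j^t$ is $e_j+o_t(1)$. Hence, by (11),
$$|\Pi_jB_jv_j|^2+|P_j^\perp B_jQ_jv_j|^2+r|Q_j^\perp v_j|^2=\rho_j^2+o_t(1).$$
By the triangle inequality in $\mathbb R^2$, it remains to bound
$$\mathcal Q=\sigma^{-2}\sum_j(\rho_j-b_j)_+^2+\langle v,D^{-1}v\rangle-s,\qquad D=D(x),$$
below by a positive constant that does not depend on $t$.

*Step 4: completing the square.* Put $\tau=r/s=\sigma^2+aM(s)$. Write $b_j=\langle\gamma_j,v_j\rangle/\sqrt n$, where $\gamma_j$ is a combination of the $\gamma_j^k$ with a unit coefficient vector. Define $y=y'+y''$ by
$$y_j'=\frac{\rho_j\gamma_j}{\tau\sqrt n},\qquad y_j''=\frac{e_j}\tau\sqrt{\frac sn}\,(X_j-x_j^t).$$
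Then $\langle y,v\rangle=\sum_j(\rho_jb_j+e_j^2)/\tau$. We claim that, up to errors $O(\varepsilon)+o_t(1)$,
$$\langle y,Dy\rangle\le\frac{aM(s)|\rho|^2}{\tau^2}+\frac{\theta|e|^2}\tau,\qquad|Dy'|^2\le\frac{aV(s)|\rho|^2}{\tau^2}\le\theta. \tag{12}$$

To prove this, note first that Proposition 1 gives $\sum_i(|y'(i)|^4+|y''(i)|^4)\le C/n$, with $C$ independent of $t$. By Cauchy–Schwarz, we may therefore replace the blocks of $D$ by $D_{s_t}(u^t(i))$ within the stated error. We may also replace $x^t$ by $x^{t+1}$.

The resulting expressions are polynomials in finitely many bounded coefficients, so they converge uniformly in $v$. The mixed terms vanish because the $\gamma_j$ are independent and centered. Given $u^t$, the vector $X-x^{t+1}$ has covariance $D_{s_t}(u^t)$. So, up to $o_t(1)$, the term $y''$ contributes
$$\frac{as}{\tau^2}\sum_{j,k}e_je_k\,\mathbb E\big[(D_s)_{jk}^2\big].$$
The matrix with entries $\mathbb E[(D_s)_{jk}^2]$ is symmetric and nonnegative, with row sums $V(s)$. Its norm is therefore at most $V(s)$. The terms in $y'$ use $\mathbb E(D_s)_{jj}=M(s)$ and $\mathbb E(D_s^2)_{jj}=V(s)$. Since $|\rho|^2\le r$, this proves (12).

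Now use the two relations
$$\frac{(\rho_j-b_j)_+^2}{\sigma^2}\ge\frac{2\rho_j(\rho_j-b_j)}\tau-\frac{\sigma^2\rho_j^2}{\tau^2},$$
$$\langle v,D^{-1}v\rangle=2\langle y,v\rangle-\langle y,Dy\rangle+|D^{-1/2}(v-Dy)|^2 .$$
The terms $\rho_jb_j$ cancel. Since $|\rho|^2+|e|^2\ge r=s\tau$ and $|Dy''|\le C|e|$, we obtain
$$\mathcal Q\ge\frac{(1-\theta)|e|^2}\tau+c\big(1-\sqrt\theta-C|e|\big)_+^2-O(\sqrt\varepsilon)-o_t(1).$$
The first two terms have a positive lower bound that is uniform in $e$, $r$ and $a$. Choose $c_1$, then $\varepsilon$ small, and then $t$ large. ∎

### D. Proof of Theorem 3

Until the last step, we take $d=0$ and condition on an admissible pattern.

*Step 1: a Lipschitz local minimizer.* The nonzero rows of $X$, the matrices $\sqrt nA_j$ and the vectors $W_j/\sigma$ form a standard Gaussian vector $\omega$. Let $\mathcal G_0$ be the event in Lemma 1, and let $\mathcal G$ be its open neighborhood of radius $\delta\sqrt n$. By Gaussian isoperimetry, $\omega$ lies within $\delta\sqrt n/2$ of $\mathcal G_0$ except with probability $e^{-cn}$.

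Since $t$ is fixed, $x^t$ is Lipschitz on $\mathcal G$. For small $\delta$, every $\omega\in\mathcal G$ therefore satisfies
$$|\nabla F(x^t)|\le c_1\varepsilon\sqrt n,\qquad\nabla^2F(x)\succeq c_1I\ \text{ for }|x-x^t|\le4\varepsilon\sqrt n .$$
So $F$ has a unique critical point $\hat x$ in this ball, and $|\hat x-x^t|\le\varepsilon\sqrt n$. Gradient descent contracts toward $\hat x$ and comes within $1/n$ of it in $O(\log n)$ steps. We may thus analyze the residual $\psi$ at $\hat x$. Its quantities (5) are within $C\varepsilon$ of $s$, with $C$ independent of $\varepsilon$, so the estimator does not return zero.

The map $\omega\mapsto\hat x$ is $C$-Lipschitz on $\mathcal G$. If $|\omega-\omega'|\le c\sqrt n$, then $\hat x(\omega')$ lies in the ball for $\omega$, and strong convexity gives the bound. For more distant pairs it follows from $|\hat x|\le C\sqrt n$. The map is also smooth, by the implicit function theorem.

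Define
$$h=\hat x-X,\qquad G=\nabla^2F(\hat x)^{-1},\qquad R=\sigma^{-2}\big(I-AGA^T/\sigma^2\big).$$
On $\mathcal G$, the vectors $h,\psi$ have norm $O(\sqrt n)$ and the matrices $G,R$ have bounded operator norm. All four are $C$-Lipschitz in the norm $|\cdot|$.

In Steps 2 to 4, expectations are restricted to $\mathcal G$. A bounded Lipschitz scalar function on $\mathcal G$ extends to the whole space with the same bounds. All our bounds are polynomial in $n$, so this has two consequences.

- Gaussian integration by parts holds up to exponentially small errors.
- By the Gaussian Poincaré inequality, two $C\sqrt n$-Lipschitz functions satisfy
$$\tfrac1n\mathbb E[T_1T_2]=\tfrac1n\mathbb E[T_1]\,\mathbb E[T_2]+O(1). \tag{13}$$

Put $\bar\alpha=\mathbb E\alpha_j$ and $\bar\beta=\mathbb E\beta_j$. By symmetry these do not depend on $j$. Let a subscript $[j]$ denote the diagonal block belonging to vector $j$. Since $\partial\psi/\partial W=R$, integration by parts in $W$ gives $\mathbb E\operatorname{tr}R_{[j]}=n\bar\alpha+O(1)$.

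*Step 2: two identities.* At the critical point, $A^T\psi=\nabla\varphi(\hat x)$ and $\sigma^2\psi=W-Ah$. Let $\partial_{bk}$ denote differentiation in an entry $A_{bk}$ of one of the blocks of $A$, with $X$ and $W$ fixed. Writing $\mathbf 1_b,\mathbf 1_k$ for coordinate vectors,
$$\partial_{bk}h=G\mathbf 1_k\psi_b-\sigma^{-2}GA^T\mathbf 1_bh_k,\qquad\partial_{bk}\psi=-R\mathbf 1_bh_k-\sigma^{-2}AG\mathbf 1_k\psi_b. \tag{14}$$
Sums over $(b,k)$ below run over these entries.

Let $f$ have rows $f(X(i),\hat x(i))$, for a function with bounded first and second derivatives. Let $f'$ be its Jacobian in $\hat x$. By (14),
$$\sum_{b,k}\partial_{bk}(\psi_bf_k)=\sum_j\Big(|\psi_j|^2\operatorname{tr}(f'G)_{[j]}-\operatorname{tr}R_{[j]}\,\langle f_j,h_j\rangle\Big)+O(n).$$
The omitted terms are $-\sigma^{-2}\psi_j^TA_jG_{[j]}f_j$ and $-\sigma^{-2}h_j^T(f'G)_{[j]}A_j^T\psi_j$. Each displayed factor is $C\sqrt n$-Lipschitz. Integrating $\langle\psi,Af\rangle$ by parts and using (13), we get
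$$\mathbb E\langle\nabla\varphi(\hat x)+\bar\alpha h,f\rangle=\bar\beta\,\mathbb E\operatorname{tr}(f'G)+O(1). \tag{15}$$

Next let $\Xi$ have one $J\times J$ block $\Xi(X(i),\hat x(i))$ for each row, given by a bounded function with bounded derivatives. Let $\varphi''$ have blocks $\nabla^2\varphi(\hat x(i))$. Then
$$\partial_{bk}(AG\Xi)_{bk}=\sigma^2R_{bb}(G\Xi)_{kk}-\sigma^{-2}(AG)_{bk}(AG\Xi)_{bk}+\big(AG\,\partial_{bk}\Xi-AG(\partial_{bk}\varphi'')G\Xi\big)_{bk}.$$
The second term sums to $O(n)$ by Cauchy–Schwarz. For the third, use (14) and fix all indices that range over $1,\dots,J$. This leaves a bounded number of sums of the form
$$\sum_{b,k,i}c_iE_{bi}E'_{ik}\big(U_{ik}\psi_b-U'_{ib}h_k\big)=\sum_ic_i\Big[(E^T\psi_j)_i(E'U^T)_{ii}-(U'E)_{ii}(E'h_j)_i\Big],$$
where the $c_i$ are bounded and the four matrices have bounded operator norm. Each sum is $O(\sqrt n(|\psi|+|h|))=O(n)$.

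Since $I=(A^TA/\sigma^2+\varphi'')G$, integrating $\operatorname{tr}(A^TAG\Xi)$ by parts and using (13) gives
$$\mathbb E\operatorname{tr}\Xi=\mathbb E\operatorname{tr}\big(\Xi(\varphi''+\bar\alpha I)G\big)+O(1). \tag{16}$$

*Step 3: Gaussian approximation.* Define
$$\zeta=\nabla\varphi(\hat x)+\bar\alpha h,\qquad u=\bar\alpha X+\zeta,\qquad\pi_\alpha=(\nabla\varphi+\alpha\,\mathrm{id})^{-1}.$$
For small $\varepsilon$, the map $\pi=\pi_{\bar\alpha}$ is well defined and nearly linear, and $\hat x(i)=\pi(u(i))$.

Let $f(X,\zeta)$ have bounded first and second derivatives. Its Jacobian in $\hat x$ is $(\partial_\zeta f)(\varphi''+\bar\alpha I)$. Combining (15) and (16), with $\Xi=\partial_\zeta f$, gives
$$\mathbb E\sum_i\big[\zeta\cdot f-\bar\beta\operatorname{div}_\zeta f\big](X(i),\zeta(i))=O(1). \tag{17}$$

For a function $T$ with bounded second and third derivatives, choose
$$f(X,\zeta)=\int_0^1\mathbb E_Z\nabla T\big(\bar\alpha X+v\zeta+\sqrt{\bar\beta(1-v^2)}\,Z\big)\,dv .$$
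Differentiation in $v$ shows that $\zeta\cdot f-\bar\beta\operatorname{div}_\zeta f=T(u)-\mathbb E_ZT(\bar\alpha X+\sqrt{\bar\beta}Z)$. By (17), replacing each $\zeta(i)$ by an independent $\sqrt{\bar\beta}Z$ changes $\mathbb E\sum_iT(u(i))$ by only $O(1)$.

This applies to $T=\operatorname{div}\pi$. The same replacement is valid for $\mathbb E|h|^2$. To see this, put $\nu=\mathrm{id}-\bar\alpha\pi$, so that in each row
$$\bar\alpha^2|h|^2=|\zeta|^2-2\zeta\cdot\nu(u)+|\nu(u)|^2 .$$
Equation (17), with $f=\zeta$ and $f=\nu(u)$, reduces the first two terms to a constant and a multiple of $\operatorname{div}\nu$. Both $\operatorname{div}\nu$ and $|\nu|^2$ are allowed choices of $T$, because $\nu$ is nearly linear.

For parameters $(\alpha,\lambda)$, put $v(i)=X(i)+\sqrt\lambda Z$ and define
$$\chi(\alpha,\lambda)=\frac1{nJ}\sum_i\mathbb E\,(\operatorname{div}\pi_\alpha)(\alpha v(i)),\qquad\mathcal E(\alpha,\lambda)=\frac1{nJ}\sum_i\mathbb E\,|\pi_\alpha(\alpha v(i))-X(i)|^2,$$
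where these two expectations are unrestricted. Evaluate them at $\bar\alpha$ and $\bar\lambda=\bar\beta/\bar\alpha^2$. Using (16) with $\Xi=(\varphi''+\bar\alpha I)^{-1}$ and (17) with $f=h$, we have, up to $O(1)$,
$$\mathbb E\operatorname{tr}G=nJ\chi,\qquad\mathbb E\langle h,\zeta\rangle=nJ\bar\beta\chi,\qquad\mathbb E|h|^2=nJ\mathcal E. \tag{18}$$

*Step 4: solving for the means.* The following two identities are exact:
$$\sigma^2\operatorname{tr}R=Jm-JN+\operatorname{tr}(\varphi''G),\qquad\sigma^2|\psi|^2=\langle W,\psi\rangle-\langle h,\zeta\rangle+\bar\alpha|h|^2 .$$
Take expectations, and use (18) together with (16) for $\Xi=I$. Up to $O(1/n)$, this gives $\bar\alpha(\sigma^2+\chi)=r$ and $\bar\beta(\sigma^2+\chi)=\bar\alpha(\sigma^2+\mathcal E)$. Equivalently, at $(\bar\alpha,\bar\lambda)$,
$$r\lambda-\sigma^2-\mathcal E(\alpha,\lambda)=O(1/n),\qquad\alpha\big(\sigma^2+\chi(\alpha,\lambda)\big)-r=O(1/n). \tag{19}$$

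The left sides are smooth in $(\alpha,\lambda)$ and affine in $\delta_K=(K-\kappa N)/n$. Set $\delta_K=0$, so that the rows have average law $p$. At $(s,1/s)$, the estimate $x=\pi_s(sv)=\eta_s(sv)$ is the posterior mean, and both left sides vanish. We check that the Jacobian there is invertible.

The posterior mean minimizes the squared error, so $\partial_\alpha\mathcal E=0$. Also, $\mathcal E(s,\lambda)\ge aM(1/\lambda)$ with equality at $\lambda=1/s$, so $\partial_\lambda\mathcal E=r\theta$. The first row of the Jacobian is therefore $(0,\,r(1-\theta))$.

For the second row, integration by parts gives $\alpha\chi=\frac a{J\lambda}\mathbb E[(v-X)\cdot x]$. Differentiating $\nabla\varphi(x)+\alpha x=\alpha v$ gives $\partial_\alpha x=D_s(sv)(v-x)$. Conditioning on $v$, we find
$$\partial_\alpha(\alpha\chi)=\frac{as}J\,\mathbb E\big[(v-x)^TD_s(sv)(v-x)\big]\ge0 .$$
The first entry of the second row is thus at least $\sigma^2$, and the inverse Jacobian is uniformly bounded.

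The point $(\bar\alpha,\bar\lambda)$ is within $C\varepsilon$ of $(s,1/s)$. Fix $\varepsilon$ small in terms of the scalar functions just considered. Taylor expansion of (19) first shows that the distance is $O(|\delta_K|+1/n)$, and then that
$$(\bar\alpha,\bar\beta)=(s,s)+\ell\,\delta_K+O(\delta_K^2+1/n), \tag{20}$$
where the bounded vector $\ell$ does not depend on $K$.

*Step 5: averaging.* The functions $\alpha_j,\beta_j$ are $C/\sqrt n$-Lipschitz on $\mathcal G$, so their variances there are $O(1/n)$. The output always satisfies $|\psi_j|^2\le2sn$. Hence the complement of $\mathcal G$ contributes negligibly, and so do inadmissible patterns, which have probability at most $2e^{-2n^{1/3}}$. Since $\mathbb E\delta_K=0$ and $\mathbb E\delta_K^2\le1/n$, averaging (20) proves the theorem for $d=0$.

For $|d|\le\sqrt n$, couple the two systems by multiplying $W_j$ by $\sigma_j/\sigma$. Except with probability $e^{-cn}$, this moves $\omega$ by $O(|d|/\sqrt n)$ and both points lie in $\mathcal G$. So $\alpha_j$ and $\beta_j$ change by $O(|d|/n)$. For $|d|>\sqrt n$, the claim follows directly from $|\psi_j|^2\le2sn$. ∎

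### E. Proofs of Theorems 4 and 5

Put $T=|U|^2/(1+s)$ and
$$\Omega(s)=\tfrac1J\,\mathbb E\big[\varpi(1-\varpi)(2T+T^2)\big].$$
Since $\mathbb E\varpi=\kappa$, equation (6) gives
$$M(s)\ge\frac\kappa{1+s},\qquad V(s)\le\frac{\kappa+\Omega(s)}{(1+s)^2}. \tag{21}$$

Let $f_0$ and $f_1$ be the densities of $\mathcal N(0,sI_J)$ and $\mathcal N(0,s(1+s)I_J)$. The density of $U$, multiplied by $\varpi(1-\varpi)$, is at most $\kappa f_1$ and at most $\sqrt{\kappa f_0f_1}$.

Under $f_1$, the variable $T$ is $s$ times a chi-square variable with $J$ degrees of freedom. Put $y=s/(2+s)$. The function $\sqrt{f_0f_1}$ has integral $(1-y^2)^{J/4}$, and after normalization it makes $T$ equal to $2y$ times such a variable. Therefore
$$\Omega(s)\le\min\Big\{\kappa\big(2s+(J+2)s^2\big),\ 4(J+3)\sqrt\kappa\,(1-y^2)^{J/4}\Big\}. \tag{22}$$

For Theorem 4, we may assume $J\ge8$. If $s\le(4J)^{-1/3}$, the first bound in (22) gives $s\Omega\le\kappa$. Otherwise $y\ge(4J)^{-1/3}/3$. Since $s\le4/(1-y^2)$, the second bound gives
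$$s\Omega\le16(J+3)\sqrt\kappa\,e^{-Jy^2/8}\le16(J+3)\sqrt\kappa\,e^{-c_*J^{1/3}}$$
for an absolute constant $c_*>0$. This is at most $\kappa$ when $J\ge C_*\log^3(1/\kappa)$. By (21), it follows that $sV(s)\le M(s)$ for all $s$. Every solution of (2) then satisfies
$$\theta\le asM(s)/r=1-s\sigma^2/r<1 .$$

For Theorem 5, note that (21) implies $r_{\rm AMP}\ge\kappa$. Every solution of (2) satisfies $s\ge(r-r_{\rm AMP})/\sigma^2$. By (22), $\Omega(s)\to0$ as $s\to\infty$. For small $\sigma$, we thus have $\theta\le(\kappa+\Omega(s))/r<1$ for all $a\in[0,1]$. ∎
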